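\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cP}{{\cal P}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\evol}{evol}
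\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\begin{document}
\begin{center}
{\Large\bf The Topology of a Lie Group Determines its Smooth\\[2mm]
Structure in the Tame Case, but not in General}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{3mm}
\noindent{\bf Abstract.}
We construct a Polish group which carries $2^{\aleph_0}$ regular
Fr\'echet--Lie group structures with pairwise non-isomorphic Lie algebras.
On the other hand, we prove that a continuous homomorphism is smooth whenever
its domain is a regular or tame Lie group and its target is modelled on a
space with a dominating norm. In particular, Milnor's question on automatic
smoothness has an affirmative answer for all tame Fr\'echet--Lie groups.\\[3mm]
{\footnotesize
{\bf AMS Subject Classification.} 22E65 (main), 22E66, 46A04, 46A63, 58B25, 58C15.\\[3mm]
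{\bf Keywords and Phrases.} Infinite-dimensional Lie group, regular Lie group,
tame Lie group, automatic smoothness, uniqueness of smooth structures,
dominating norm, H\"older condition.}

\section*{Introduction}
Continuous homomorphisms between finite-dimensional Lie groups are smooth.
Milnor asked in \cite{Mi1} whether the same is true of Lie groups modelled on
complete locally convex spaces (see \cite{FUN} for an account of his
questions). Behind this stands a more basic problem:
{\em Can one topological group be a Lie group in two different ways?}
The natural class in which to ask is that of Milnor's regular Lie groups
\cite{Mi2}, for which a simply connected group is determined by its Lie
algebra. By \cite{HS}, regularity is not a consequence of completeness.

The affirmative results known to us are of two kinds. Some require special
groups: locally exponential groups \cite[Thm.\,7.2.4]{GN}, regular groups whose
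Lie algebras are pro-Lie algebras \cite[Prop.\,7.10]{HN}, or a locally
exponential domain and a target whose continuous one-parameter groups are
already under control \cite[Prop.\,3.7]{SOL}. The others require more than
continuity. Gl\"ockner showed that H\"older continuous homomorphisms are
smooth, both in Milnor's setting \cite{HOL} and in convenient differential
calculus \cite{CON}. The latter paper was the starting point of this one.

We show that the answer depends on an interpolation property of the modelling
space. A continuous norm $\|.\|$ on a locally convex space is called
{\em dominating\/} if for every continuous seminorm $q$ there is a continuous
seminorm $r$ with
\[
q(x)\leq \|x\|^{1/2}\,r(x)^{1/2}\qquad\mbox{for all $x$.}
\]
It is called {\em weakly dominating\/} if this holds with exponents $\theta$
and $1-\theta$, where $\theta\in\;]0,1[$ may depend on~$q$. For Fr\'echet
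spaces, these are Vogt's properties (DN) and $(\underline{\rm DN})$
\cite{Vo1,Vo2}. Banach spaces, tame Fr\'echet spaces, spaces of smooth sections
over compact manifolds and spaces of compactly supported smooth sections all
have dominating norms.\\[3mm]
{\bf Main Theorem.}
{\em
\begin{itemize}
\item[\rm (a)]
Let $G$ and $H$ be Lie groups modelled on Mackey complete spaces. Assume that
$G$ is regular or tame, and that $L(H)$ has a dominating norm. Then every
continuous homomorphism $G\to H$ is smooth. In particular, continuous
homomorphisms between tame Fr\'echet--Lie groups are smooth.
\item[\rm (b)]
There is a contractible Polish group with regular Fr\'echet--Lie group
structures $G_J$, $J\sub\N$, all compatible with its topology, such that
$L(G_J)$ and $L(G_{J'})$ are isomorphic as abstract Lie algebras only if $J$
and $J'$ differ by a finite set. All $G_J$ are diffeomorphic to one Fr\'echet
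space, and this space has a weakly dominating norm.
\end{itemize}}
\noindent
Part (a) is Theorem~\ref{mainA}, and part (b) is Theorem~\ref{mainB}.
In (a), nothing is assumed about the target except the isomorphism type of its
modelling space. It follows that a topological group has at most one regular
Lie group structure with a dominating norm.

Part (b) gives a negative answer to Milnor's question in general, but its point
is a stronger conclusion. The mere existence of a non-smooth homomorphism would
leave open whether the smooth structure is unique. Here the smooth structure is
not unique even up to isomorphism, so no construction from the topological
group can recover the Lie algebra. Part (b) also shows that ``dominating''
cannot be replaced with ``weakly dominating'' in (a). Since Milnor's calculus
and the convenient one agree on Fr\'echet spaces \cite{KaM}, the examples
belong to both theories.

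Two questions are not settled here. We do not know whether a regular Lie group
with a dominating norm can have a second regular structure without one. Nor do
we know whether (b) is possible with nuclear modelling spaces.\\[3mm]
{\bf Strategy of proof.}
For (a), we show that continuity implies H\"older continuity, and apply
Gl\"ockner's theorem. The tool is a comparison of the powers of $x\in G$ with
those of its image. A dominating norm forces the latter to leave a fixed
identity neighbourhood in polynomial time. Regularity keeps the former inside
a given neighbourhood for a polynomial time. Estimates on powers of this kind
go back to the solution of Hilbert's fifth problem (see \cite{Ros}). Linear
estimates for $C^0$-regular groups are due to Hanusch \cite{Han}.

The proof of (b) has three steps.
\begin{itemize}
\item
The orthogonal group $O(A)$ of a Fr\'echet $*$-algebra $A$ need not be a
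manifold. We show that it becomes a regular Lie group after multiplication by a
vector group, provided that it is smoothly contractible and that the linear
differential equations defining its paths can be solved.
\item
We construct algebras $A_J$ which satisfy these two conditions and all have the
same orthogonal group, with the same topology.
\item
We read off $J$, up to a finite set, from the eigenvalues of inner derivations.
\end{itemize}
The first step combines the path group of \cite{KM2} with the absorption trick
of Eilenberg and Pe\l czy\'nski; for a topological counterpart see
Toru\'nczyk's factor theorem \cite{Tor}. The contraction in the second step
uses Whitehead's rotation and infinite repetition, as in Kuiper's theorem
\cite{Kui}. It also uses a smooth path of isometries of the type familiar from
the $K$-theory of locally convex algebras \cite{Cun}.\\[3mm]
{\bf The core idea.}
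In the product $SO(2)^\N$, rotation of the $n$-th circle with speed $c_n$
defines a continuous one-parameter group, however fast the $c_n$ grow. A Lie
group structure would have to declare which sequences of speeds are admissible,
and the topology gives no hint. Of course, $SO(2)^\N$ is not locally
contractible. We therefore enlarge the $n$-th circle to a contractible group of
orthogonal operators, which differ from the identity essentially on the first
$o(\gamma_n)$ summands of a Hilbert sum. Here $\gamma_n$ is a fixed sequence.
The contraction of these operators needs speeds which are only polynomial
in~$\gamma_n$. The topology tolerates speeds up to $e^{o(\gamma_n)}$. Between
these two bounds there is room for many speed limits $e^{o(\beta_n)}$, and
each of them yields a Lie group structure.\\[3mm]
{\bf Organization of the paper.}
Section~\ref{secprel} fixes the terminology. Sections~\ref{secpow}
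and~\ref{secA} prove (a), apart from an application of the Nash--Moser theorem
which is deferred to the appendix. The remaining sections are independent of
these. Section~\ref{secfac} contains the first step towards (b),
Sections~\ref{secalg}--\ref{seccon} the second, and Section~\ref{secinv} the
third. The steps are put together in Section~\ref{secB}.

\section{Preliminaries}\label{secprel}
\begin{numba}
All vector spaces are real, and $\N=\{1,2,\ldots\}$. Smoothness is understood
in the sense of Michal and Bastiani, as in \cite{Mi2,GN}. Lie groups are
modelled on Mackey complete locally convex spaces, and a chart around $1$ takes
$1$ to~$0$. A $C^1$-path $g\colon[0,1]\to G$ is determined by $g(0)$ and its
left logarithmic derivative $\delta g=g^{-1}g'$. The group $G$ is
{\em regular\/} if each $\xi\in C^\infty([0,1],L(G))$ equals $\delta g$ for a
smooth path $g$ with $g(0)=1$, and $\xi\mapsto g(1)$ is smooth. A {\em tame\/}
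Lie group is a tame Fr\'echet manifold with smooth tame group operations, in
the sense of Hamilton \cite{Ham}.
\end{numba}
\begin{numba}\label{taylor}
Let $\sigma$ be a smooth map on a $0$-neighbourhood with $\sigma(0)=0$, and let
$p$ be a continuous seminorm on its target. Then there is a continuous seminorm
$q$, whose closed unit ball lies in the domain of $\sigma$, such that
\[
p(\sigma(v))\leq q(v)\quad\mbox{and}\quad
p\big(\sigma(v)-d\sigma(0,v)\big)\leq q(v)^2\qquad\mbox{whenever $q(v)\leq1$.}
\]
This follows from Taylor's formula and the continuity of $d\sigma$ and
$d^2\sigma$ at the origin. If $\sigma$ depends smoothly on a parameter in
$[0,1]$, then by compactness $q$ can be chosen independent of the parameter.
\end{numba}
\begin{numba}\label{superpos}
Let $K$ be compact and $\sigma\colon E\to F$ a smooth map between Fr\'echet
spaces. Composition with $\sigma$ is a smooth map $C(K,E)\to C(K,F)$, whose
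derivative is composition with $d\sigma$. The same holds for maps on open
subsets. Let $c_0(E)$ be the Fr\'echet space of null sequences in $E$. Taking
$K=\N\cup\{\infty\}$, we see that termwise application of $\sigma$ is a smooth
map $c_0(E)\to c_0(F)$ if $\sigma(0)=0$.
\end{numba}
\begin{numba}\label{hoelder}
We use the following theorem of Gl\"ockner \cite{HOL}. Let $f\colon G\to H$ be
a homomorphism of Lie groups, and let $\tilde f$ be its expression in charts
around~$1$. Suppose that $f$ is {\em H\"older continuous at $1$}. This means
that there is $\alpha\in\;]0,1]$ such that, for each continuous seminorm $q$,
there are a continuous seminorm $p$ and a constant $C$ with
$q(\tilde f(v))\leq Cp(v)^\alpha$ on some $0$-neighbourhood.
Then $f$ is smooth.
\end{numba}
\begin{numba}\label{exDN}
The existence of a dominating norm passes to subspaces. By the Cauchy--Schwarz
inequality, it also passes to countable locally convex direct sums, on which
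one takes the sum of the given norms. A tame Fr\'echet space is a subspace of
the space $\Sigma(B)$ of sequences in a Banach space $B$ for which all
$\|x\|_n=\sum_je^{nj}\|x_j\|$ are finite. It has a dominating norm because
$\|x\|_n^2\leq\|x\|_0\|x\|_{2n}$. This covers the smooth sections of a vector
bundle over a compact manifold. A partition of unity embeds the compactly
supported smooth sections over a $\sigma$-compact manifold into a direct sum of
such spaces.
\end{numba}

\section{Powers of elements near the identity}\label{secpow}
\begin{la}\label{escape}
Let $\psi$ be a chart around $1$ of a Lie group $H$ whose modelling space has a
dominating norm $\|.\|$. Then the domain of $\psi$ contains an identity
neighbourhood $Q$ such that, for all integers $m\geq0$,
\[
y,y^2,y^4,\ldots,y^{2^m}\in Q\quad\Longrightarrow\quad\|\psi(y)\|\leq2^{-m/2}.
\]
\end{la}
\begin{proof}
The map $\sigma(v)=\psi(\psi^{-1}(v)^2)$ satisfies $d\sigma(0,v)=2v$.
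By {\bf\ref{taylor}}, there is a seminorm $q$ with
$\|\sigma(v)-2v\|\leq q(v)^2$ for $q(v)\leq1$. Choose continuous seminorms
$r,s$ with $q^2\leq\|.\|\,r$ and $r^2\leq\|.\|\,s$. Then
\[
\|\sigma(v)-2v\|\leq\|v\|\,\big(\|v\|\,s(v)\big)^{1/2}
\qquad\mbox{if $q(v)\leq1$.}
\]
Let $\psi(Q)$ be the set where $q(v)\leq1$, $\|v\|\leq1$ and
$s(v)\leq\frac14$. On this set, $\|\sigma(v)\|\geq\frac32\|v\|$. The hypothesis
on $y$ therefore gives $\|\psi(y)\|\leq(2/3)^m\leq2^{-m/2}$.
\end{proof}
\begin{la}\label{stay}
Let $G$ be a regular or tame Lie group, $\phi$ a chart around $1$, and $U$ an
identity neighbourhood. There are $k\in\N$ and a continuous seminorm $p$, with
closed unit ball in the range of $\phi$, such that for all $n\in\N$
\[
p(v)\leq n^{-k}\quad\Longrightarrow\quad\phi^{-1}(v)^n\in U.
\]
\end{la}
\begin{proof}
There are $k\in\N$ and a continuous seminorm $q$ on $L(G)$ with the following
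property: a smooth path $g$ with $g(0)=1$ ends in $U$ if
$q((\delta g)^{(i)}(t))\leq1$ for all $i<k$ and $t\in[0,1]$. For regular $G$,
this expresses the continuity of $\delta g\mapsto g(1)$ at~$0$. For tame $G$,
it follows from Lemma~\ref{tame}.

Fix a smooth $\chi\colon[0,1]\to[0,1]$ which is $0$ near $0$ and $1$ near~$1$.
For $v$ in a small convex $0$-neighbourhood, put $g_v(t)=\phi^{-1}(\chi(t)v)$
and $\xi_v=\delta g_v$. The map $(v,t)\mapsto\xi_v(t)$ is smooth and vanishes
for $v=0$. By {\bf\ref{taylor}}, there is a continuous seminorm $p$ such that
$q(\xi_v^{(i)}(t))\leq p(v)$ for all $i<k$, all $t$, and $p(v)\leq1$.

Let $p(v)\leq n^{-k}$ and $x=\phi^{-1}(v)$. The path given by
$g(t)=x^jg_v(nt-j)$ on $[j/n,(j+1)/n]$, for $0\leq j<n$, is smooth and joins
$1$ to~$x^n$. On that interval, $\delta g(t)=n\,\xi_v(nt-j)$. Hence
$q((\delta g)^{(i)})\leq n^{i+1}p(v)\leq1$ for $i<k$, and so $x^n\in U$.
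\end{proof}

\section{A dominating norm makes homomorphisms smooth}\label{secA}
\begin{thm}\label{mainA}
Let $G$ be a regular or tame Lie group, and let $H$ be a Lie group modelled on
a space with a dominating norm. Then every continuous homomorphism
$f\colon G\to H$ is smooth.
\end{thm}
\begin{proof}
Choose charts $\phi,\psi$ around $1$ and put
$\tilde f=\psi\circ f\circ\phi^{-1}$. Take $Q$ from Lemma~\ref{escape}, and
take $k$ and $p$ from Lemma~\ref{stay} for $U=f^{-1}(Q)$.
If $p(v)\leq2^{-km}$, then $y=f(\phi^{-1}(v))$ satisfies $y^n\in Q$ for all
$n\leq2^m$. Hence $\|\tilde f(v)\|\leq2^{-m/2}$. Choosing $m$ as large as
possible (or letting $m\to\infty$ if $p(v)=0$), we obtain
\[
\|\tilde f(v)\|\leq\sqrt2\;p(v)^{1/(2k)}\qquad\mbox{for $p(v)\leq1$.}
\]
Now let $q$ be any continuous seminorm on $L(H)$, and choose $r$ with
$q^2\leq\|.\|\,r$. Since $f$ is continuous, $r(\tilde f(v))\leq1$ on a
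$0$-neighbourhood. If also $p(v)\leq1$, then
$q(\tilde f(v))\leq2\,p(v)^{1/(4k)}$. The exponent does not depend on~$q$.
Thus $f$ is H\"older continuous at $1$, and {\bf\ref{hoelder}} applies.
\end{proof}
\begin{cor}
Continuous homomorphisms between tame Lie groups are smooth. A topological
group has at most one compatible Lie group structure which is either tame, or
regular with a dominating norm.
\end{cor}
\begin{proof}
Tame spaces have dominating norms by {\bf\ref{exDN}}. For the second assertion,
apply the theorem to the identity map in both directions.
\end{proof}

\section{Orthogonal groups as factors of Lie groups}\label{secfac}
\begin{numba}
Let $A$ be a Fr\'echet space with a continuous associative multiplication and a
continuous involution. We do not assume that the seminorms can be chosen
submultiplicative. Let $A^+=\R1\oplus A$ be the unitization, and put
\[
O(A)=\{u\in1+A\colon u^*u=uu^*=1\},\qquad\fo(A)=\{x\in A\colon x^*=-x\}.
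\]
With the topology induced by $A^+$, the set $O(A)$ is a topological group.
We also need the spaces
\[
V(A)=C^\infty([0,1],\fo(A)),\qquad P(A)=C^\infty([0,1],A^+).
\]
Under pointwise operations, $P(A)$ is again a Fr\'echet $*$-algebra.
Let $\cP\sub P(A)$ be the group of paths in $O(A)$ which start at~$1$.
\end{numba}
\begin{defn}
We call $A$ {\em admissible\/} if the following conditions hold.
\begin{itemize}
\item[(E)]
There is a smooth map $\Evol\colon V(A)\to P(A)$ with values in $\cP$ such that
$\Evol(\xi)'=\Evol(\xi)\,\xi$ for all $\xi$.
\item[(C)]
There is a smooth map $c\colon1+A\to P(A)$ such that $c(1)$ is the constant
path $1$, and such that $c(u)\in\cP$ and $c(u)(1)=u$ for all $u\in O(A)$.
\end{itemize}
\end{defn}
\begin{prop}\label{factor}
Let $A$ be admissible, $Z$ a Fr\'echet space, and $Y=c_0(V(A))\times Z$. Then
the topological group $G=O(A)\times Y$ has a compatible regular Lie group
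structure with the following properties.
\begin{itemize}
\item[\rm (a)]
$G$ is diffeomorphic to $Y$.
\item[\rm (b)]
A map from a manifold to $G$ is smooth if and only if it is smooth as a map
into $A^+\times Y$.
\item[\rm (c)]
$L(G)=\fo(A)\times Y$, with bracket $[(x,y),(x',y')]=(xx'-x'x,0)$.
\end{itemize}
\end{prop}
\begin{proof}
Write $V=V(A)$. The quadratic map
\[
\delta\colon P(A)\to V,\qquad\delta g={\textstyle\frac12}\big(g^*g'-(g')^*g\big)
\]
is smooth, and $\delta g=g^*g'$ for $g\in\cP$. It maps $\cP$ bijectively onto
$V$, with inverse $\Evol$. Indeed, $\delta\Evol(\xi)=\xi$, and for $g\in\cP$
the path $g\Evol(\delta g)^*$ has derivative~$0$.

Put $\evol(\xi)=\Evol(\xi)(1)$ and $F=\{\eta\in V\colon\evol(\eta)=1\}$.
Each $g\in\cP$ factors uniquely as $c(u)h$, where $u\in O(A)$, $h\in\cP$ and
$h(1)=1$. Hence the smooth maps
\begin{align*}
\Theta&\colon(1+A)\times V\to V,&
\Theta(u,\eta)&=\delta\big(c(u)\Evol(\eta)\big),\\
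\Xi&\colon V\to(1+A)\times V,&
\Xi(\xi)&=\Big(\evol(\xi),\;\delta\big(c(\evol(\xi))^*\Evol(\xi)\big)\Big)
\end{align*}
restrict to mutually inverse bijections between $O(A)\times F$ and $V$.
They match $(1,0)$ with~$0$.

We now shift the group coordinates of a null sequence by one place. Define
\[
\Phi\colon(1+A)\times c_0(V)\to c_0(V),\qquad
\Phi\big(u_0,(\xi_i)_{i\geq1}\big)=\big(\Theta(u_{i-1},\eta_i)\big)_{i\geq1},
\]
where $(u_i,\eta_i)=\Xi(\xi_i)$ for $i\geq1$. In the other direction, define
\[
\Psi\colon c_0(V)\to(1+A)\times c_0(V),\qquad
\Psi\big((\zeta_i)_{i\geq1}\big)=\big(u_0,(\Theta(u_i,\eta_i))_{i\geq1}\big),
\]
where now $(u_{i-1},\eta_i)=\Xi(\zeta_i)$. In the coordinate $u-1\in A$, both
maps are composed of shifts and of termwise applications of smooth maps which
preserve~$0$. They are therefore smooth, by {\bf\ref{superpos}}. By
construction, $\Psi$ is a bijection onto $O(A)\times c_0(V)$, and the
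restriction of $\Phi$ is its inverse.

Use the restriction of $\Phi\times{\rm id}_Z$ as a global chart $G\to Y$. It is
a homeomorphism, and (a) holds. The inclusion $\iota\colon G\to(1+A)\times Y$
is smooth because $\Psi$ is, and it has a smooth left inverse because $\Phi$ is
smooth. This gives (b). In particular, the group operations
$(u,y)(u',y')=(uu',y+y')$ and $(u,y)^{-1}=(u^*,-y)$ are smooth.

The map $T_1\iota$ has a continuous left inverse. It thus identifies $L(G)$
with a topological vector subspace of $A\times Y$. Differentiating $u^*u=1$
shows that this subspace lies in $\fo(A)\times Y$. In this identification, a
smooth path $(g,y)$ in $G$ has logarithmic derivative $(g^*g',y')$. Given
$\xi\in V$ and $\zeta\in C^\infty([0,1],Y)$, the path
\[
t\mapsto\Big(\Evol(\xi)(t),\int_0^t\zeta(s)\,ds\Big)
\]
is smooth in $G$ by (b), and its logarithmic derivative is $(\xi,\zeta)$. Hence
$L(G)=\fo(A)\times Y$. The endpoint of the path depends smoothly on
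$(\xi,\zeta)$, again by (b), so $G$ is regular. Finally,
$\Ad(u,y)(x',y')=(ux'u^*,y')$, and differentiation gives the bracket.
\end{proof}

\section{Many algebras with one orthogonal group}\label{secalg}
\begin{numba}\label{hilbert}
Let $\cH=\bigoplus_{j\geq0}\cH_j$ be the Hilbert sum of copies $\cH_j$ of the
real Hilbert space $\ell^2$. We write $\|.\|$ for the operator norm on
$B(\cH)$. Let $E_{ij}$ be the partial isometry which identifies $\cH_j$ with
$\cH_i$, and let $Q_r$ be the projection onto $\bigoplus_{j\geq r}\cH_j$.
Fix an orthonormal basis $(e_a)_{a\in\N}$ of $\cH$ such that each $e_a$ lies in
one of the summands, and $e_1,e_2\in\cH_0$. For $v,w\in\cH$, let $v\wedge w$ be
the operator $z\mapsto\langle w,z\rangle v-\langle v,z\rangle w$.

Let $S_0=\sum_jE_{j+1,j}$ be the shift. Choose isometries
$S_1,S_2,\ldots\colon\cH\to\cH$ with mutually orthogonal ranges
inside~$\cH_0$. Then all of $S_0,S_1,S_2,\ldots$ have mutually orthogonal
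ranges. For a matrix $m=(m_{ab})_{a,b\in\{0,1\}}$ of operators and
$\nu\in\{0,1\}$, put
\[
\rho_\nu(m)=\sum_{i=\nu,\,\nu+2,\,\nu+4,\ldots}\;\;
\sum_{a,b\in\{0,1\}}S_{i+a}\,m_{ab}\,S_{i+b}^*.
\]
This is a block diagonal operator with infinitely many copies of $m$. So
$\rho_0$ and $\rho_1$ are isometric $*$-homomorphisms $M_2(B(\cH))\to B(\cH)$.

Let $\cC$ be the smallest norm closed $*$-subalgebra of $B(\cH)$ which contains
all $E_{ij}$ and all $e_a\wedge e_b$, and satisfies
$\rho_\nu(M_2(\cC))\sub\cC$ for $\nu=0,1$. It is separable, being the closure
of an ascending union of separable algebras.
\end{numba}
\begin{numba}
For $x\in\cC$, integers $r\geq0$ and real $k\geq0$, put
\[
\tau_r(x)=\max\{\|xQ_r\|,\|Q_rx\|\},\qquad|x|_k=\sup_{r\geq0}e^{kr}\tau_r(x).
\]
Then $\|x\|=|x|_0\leq|x|_k=|x^*|_k$. Since
$\tau_r(xy)\leq\max\{\|x\|\tau_r(y),\tau_r(x)\|y\|\}$, we also have
$|xy|_k\leq|x|_k|y|_k$. Hence
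\[
\cB=\{x\in\cC\colon|x|_k<\infty\mbox{ for all }k\}
\]
is a Fr\'echet $*$-algebra. It is separable, because
$|x-(1-Q_R)x(1-Q_R)|_k\leq2e^{-R}|x|_{k+1}$, and the norms $|.|_k$ are all
equivalent on $(1-Q_R)\,\cC\,(1-Q_R)$.
\end{numba}
\begin{defn}
For $J\sub\N$ and $n\in\N$, put
\[
\gamma_n=(2n+1)!\,,\qquad
\beta_n=\beta_n^J=\begin{cases}(2n)!&\mbox{if $n\in J$,}\\
(2n+1)!&\mbox{if $n\notin J$.}\end{cases}
\]
Let $A_J$ be the space of all sequences $x=(x_n)_{n\in\N}$ in $\cB$ such that
\[
\|x\|^J_{k,\ve}=\sup_n\,\max\big\{e^{-\ve\beta_n}\|x_n\|,\;
e^{-\ve\gamma_n}|x_n|_k\big\}
\]
is finite for all $k\geq0$ and $\ve\in\;]0,1]$. We omit the superscript if $J$
is understood.
\end{defn}
These norms increase with $k$ and decrease with $\ve$. For the componentwise
operations, we have $\|x^*\|_{k,\ve}=\|x\|_{k,\ve}$ and
\begin{equation}\label{mult}
\|xy\|_{k,\ve}\leq\|x\|_{k,\ve/2}\,\|y\|_{k,\ve/2}.
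\end{equation}
So $A_J$ is a Fr\'echet $*$-algebra. It is separable, as the finitely supported
sequences are dense. We identify the unit of $A_J^+$ with the constant sequence
of identity operators.
\begin{la}\label{same}
The topological group $O(A_J)$ does not depend on $J$.
\end{la}
\begin{proof}
We have $\|.\|^\emptyset_{k,\ve}\leq\|.\|^J_{k,\ve}$, so
$O(A_J)\sub O(A_\emptyset)$ continuously. Conversely, let
$u,v\in O(A_\emptyset)$. Their components are orthogonal operators, whence
$\|u_n-v_n\|\leq2$. Treating $n\leq N$ and $n>N$ separately, we find that
\[
\|u-v\|^J_{k,\ve}\leq
\max\big\{e^{\ve\gamma_N}\|u-v\|^\emptyset_{k,\ve},\;2e^{-\ve(2N)!}\big\}
\qquad\mbox{for every $N\in\N$.}
\]
For $v=1$, this shows that $u\in O(A_J)$. Since the second term tends to $0$ as
$N\to\infty$, the inclusion $O(A_\emptyset)\to O(A_J)$ is continuous.
\end{proof}
The next lemma provides one vector group which can be used for all $J$.
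\begin{la}\label{common}
The separable Fr\'echet space
$Y=c_0(V(A_\emptyset))\times c_0(V(A_\N))$ has a weakly dominating norm.
For each $J$, it is isomorphic to
$c_0(V(A_J))\times c_0(V(A_{\N\setminus J}))$.
\end{la}
\begin{proof}
Exchanging the components with index in $J$ is an isomorphism of $*$-algebras
$A_\emptyset\times A_\N\to A_J\times A_{\N\setminus J}$. This gives the second
assertion.

For fixed $x\in A_J$, the function $(k,\ve)\mapsto\|x\|_{k,\ve}$ is a supremum
of multiples of exponentials of linear functions. It is therefore
logarithmically convex. With $\theta=\ve/2$, we get
\[
\|x\|_{k,\ve}\leq\|x\|_{0,1}^{\,\theta}\,\|x\|_{k',\ve'}^{1-\theta},
\qquad k'=\frac k{1-\theta},\quad\ve'=\frac\theta{1-\theta}.
\]
Thus $\|.\|_{0,1}$ is weakly dominating on $A_J$. For a seminorm $q$ on $A_J$
and a smooth path $\xi$, let
$q_m(\xi)=\max_{i\leq m}\sup_tq(\xi^{(i)}(t))$. The Landau--Kolmogorov
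inequality gives $q_m\leq C_m\,q_0^{1/2}q_{2m}^{1/2}$. Hence
$\sup_t\|\xi(t)\|_{0,1}$ is weakly dominating on $V(A_J)$. Taking suprema, the
property passes to spaces of null sequences and to finite products.
\end{proof}

\section{Solving the evolution equation}\label{secevol}
\begin{la}\label{lemE}
Each $A_J$ satisfies condition {\rm (E)}.
\end{la}
\begin{proof}
Let $\xi\in V(A_J)$. For each $n$, solve $u_n'=u_n\xi_n$, $u_n(0)=1$ in the
Banach algebra $\R1+\cC$. The solution is invertible and lies in $1+\cC$. It is
orthogonal because $(u_nu_n^*)'=0$. Since $(u_n^*)'=-\xi_nu_n^*$, we have
\begin{align*}
(u_n(t)-1)Q_r&=\int_0^tu_n\xi_nQ_r\,ds,\\
Q_r(u_n(t)-1)&=-Q_r(u_n(t)^*-1)\,u_n(t)
=\Big(\int_0^tQ_r\xi_nu_n^*\,ds\Big)u_n(t).
\end{align*}
By orthogonality, $\tau_r(u_n(t)-1)\leq\int_0^t\tau_r(\xi_n(s))\,ds$.
Hence $u_\xi(t):=(u_n(t))_n$ belongs to $O(A_J)$, and
\begin{equation}\label{linear}
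\|u_\xi(t)-1\|_{k,\ve}\leq t\,\sup_s\|\xi(s)\|_{k,\ve}.
\end{equation}
The same argument on $[t_0,t]$ bounds $\|u_\xi(t_0)^*u_\xi(t)-1\|_{k,\ve}$ by
$(t-t_0)\sup_s\|\xi(s)\|_{k,\ve}$. In view of (\ref{mult}), the path $u_\xi$ is
continuous in $A_J^+$. The equation $u_\xi(t)=1+\int_0^tu_\xi\xi\,ds$ holds in
each component, and hence in $A_J^+$. So $u_\xi$ is smooth and
$u_\xi'=u_\xi\xi$. Put $\Evol(\xi)=u_\xi$.

It remains to prove smooth dependence on $\xi$. Integrating the derivative of
$u_\xi u_\eta^*$ gives
\begin{equation}\label{duhamel}
u_\xi(t)-u_\eta(t)=\Big(\int_0^tu_\xi\,(\xi-\eta)\,u_\eta^*\,ds\Big)u_\eta(t).
\end{equation}
By (\ref{mult}), (\ref{linear}) and (\ref{duhamel}), the map $\Evol$ is
continuous into $C([0,1],A_J^+)$. Applying (\ref{duhamel}) with
$\xi=\eta+h\zeta$ and letting $h\to0$, we find that
\[
d\Evol(\eta,\zeta)(t)=\Big(\int_0^tu_\eta\,\zeta\,u_\eta^*\,ds\Big)u_\eta(t).
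\]
The right-hand side is a continuous multilinear expression in $u_\eta$ and
$\zeta$. By induction, $\Evol$ is smooth into $C([0,1],A_J^+)$. Finally,
$u_\xi^{(m)}$ is the product of $u_\xi$ with a polynomial in
$\xi,\ldots,\xi^{(m-1)}$, and so it also depends smoothly on $\xi$. Therefore
$\Evol$ is smooth into $P(A_J)$.
\end{proof}

\section{A smooth contraction}\label{seccon}
The contraction first clears the summand $\cH_0$. It then uses the free space
to cancel $u$ against infinitely many copies of $u^*$ and $u$. All operations
on $\cB$ are applied to sequences componentwise.
\begin{numba}
By rescaling one fixed function, choose smooth functions
$\theta_j\colon[0,1]\to[0,\frac\pi2]$ for $j\geq0$ such that
\[
\theta_j(t)=0\;\mbox{ for }t\leq{\textstyle\frac1{j+2}},\qquad
\theta_j(t)={\textstyle\frac\pi2}\;\mbox{ for }t\geq{\textstyle\frac1{j+1}},
\qquad|\theta_j^{(m)}|\leq C_m(j+2)^{2m}.
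\]
Then $\sin\theta_j\cos\theta_{j+1}=0$ everywhere. Hence
\[
T_t=\sum_{j\geq0}\big(\cos\theta_j(t)\,E_{jj}+\sin\theta_j(t)\,E_{j+1,j}\big)
\]
is an isometry of $\cH$ for each $t$. We have $T_0=1$ and $T_1=S_0$.
\end{numba}
The following estimate is the reason why different speed limits can coexist.
\begin{la}\label{shift}
The assignment $x\mapsto(t\mapsto T_txT_t^*)$ is a continuous linear map
$A_J\to C^\infty([0,1],A_J)$.
\end{la}
\begin{proof}
First let $x\in\cB$. Put $x_{ij}(t)=T_tE_{ii}xE_{jj}T_t^*\in\cC$ and
$r=\max\{i,j\}$. Since $\|E_{ii}xE_{jj}\|\leq\tau_r(x)$, we have
\[
\|x_{ij}^{(m)}(t)\|\leq C\,(r+2)^{2m}\,\tau_r(x).
\]
Here and below, $C$ may depend on $m$, $k$ and $\ve$, but on nothing else. The
operator $x_{ij}^{(m)}(t)$ is annihilated by $Q_{r+2}$ on either side, and
there are $2r+1$ pairs $(i,j)$ with a given~$r$. Thus the series
$T_txT_t^*=\sum_{i,j}x_{ij}(t)$ converges in $C^\infty([0,1],\cB)$, and
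\begin{equation}\label{series}
|\partial_t^m(T_txT_t^*)|_k\leq
C\sum_{r\geq0}(r+2)^{2m+1}e^{kr}\tau_r(x)\leq C\,|x|_{k+1}.
\end{equation}
For the operator norm we need a better bound. Take $k=0$ in (\ref{series}), and
split the sum at $r=\gamma_n$. Use $\tau_r(x)\leq\|x\|$ in the first part and
$\tau_r(x)\leq e^{-2r}|x|_2$ in the second. This gives
\begin{equation}\label{opnorm}
\|\partial_t^m(T_txT_t^*)\|\leq
C\big(\gamma_n^{2m+2}\|x\|+e^{-\gamma_n}|x|_2\big)\qquad\mbox{for every $n$.}
\end{equation}
Now let $x\in A_J$, and apply (\ref{series}) and (\ref{opnorm}) to~$x_n$.
Because $\log\gamma_n=o(\beta_n)$, the sequence
$\gamma_n^{2m+2}e^{-\ve\beta_n/2}$ is bounded. The componentwise derivatives
therefore satisfy
\[
\|\partial_t^m(T_txT_t^*)\|_{k,\ve}\leq C\,\|x\|_{k+2,\ve/2}
\qquad\mbox{for all $t\in[0,1]$.}
\]
As this holds for all $m$, Taylor's formula in each component shows that they
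are derivatives in~$A_J$. The estimate also gives the asserted continuity.
\end{proof}
\begin{la}\label{repeat}
The maps $\rho_0$ and $\rho_1$ induce continuous $*$-homomorphisms
$M_2(A_J)\to A_J$.
\end{la}
\begin{proof}
Let $m\in M_2(\cB)$. Then $\rho_\nu(m)\in\cC$ and
$\|\rho_\nu(m)\|\leq2\max_{a,b}\|m_{ab}\|$. For $r\geq1$, we have
$Q_rS_0=S_0Q_{r-1}$, and $Q_rS_i=0$ if $i\geq1$. Hence $Q_r\rho_1(m)=0$ and
\[
Q_r\rho_0(m)=S_0Q_{r-1}\big(m_{00}S_0^*+m_{01}S_1^*\big).
\]
The same applies to $m^*$. Thus $|\rho_\nu(m)|_k\leq2e^k\max_{a,b}|m_{ab}|_k$.
\end{proof}
\begin{la}\label{lemC}
Each $A_J$ satisfies condition {\rm (C)}.
\end{la}
\begin{proof}
Let $R_t$ be the scalar $2\times2$ rotation matrix with angle $\pi t/2$.
For $u\in1+A_J$ and $t\in[0,1]$, define
\begin{align*}
w_t&=\diag(u,1)\,R_t\,\diag(u^*,1)\,R_t^{-1}\;\in\;1+M_2(A_J),\\
a_t&=\big(1+\rho_0(w_t-1)\big)\big(1+\rho_1(w_t-1)\big),\\
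b_t&=1+T_t(u-1)T_t^*,\\
c(u)(t)&=a_t\,b_t^*\,u.
\end{align*}
By Lemmas~\ref{shift} and~\ref{repeat}, the map $c\colon1+A_J\to P(A_J)$ is a
continuous polynomial in $u-1$, and hence smooth. Clearly $c(1)=1$.

Let $u\in O(A_J)$. Then $w_t$ is orthogonal. The maps $\rho_0$, $\rho_1$ and
$x\mapsto T_txT_t^*$ are $*$-homomorphisms, so $a_t$ and $b_t$ are orthogonal
too. At $t=0$ we have $w_0=1$, $a_0=1$ and $b_0=u$, whence $c(u)(0)=1$.

At $t=1$ we have $w_1=\diag(u,u^*)$. On the ranges of $S_0,S_1,S_2,\ldots$, the
two factors of $a_1$ therefore act as
\[
u\oplus u^*\oplus u\oplus u^*\oplus\cdots\qquad\mbox{and}\qquad
1\oplus u\oplus u^*\oplus u\oplus\cdots,
\]
respectively. On the orthogonal complement of these ranges, both act as the
identity. Thus $a_1=1+S_0(u-1)S_0^*=b_1$, and $c(u)(1)=u$.
\end{proof}

\section{Telling the Lie algebras apart}\label{secinv}
Let $\fg_J=\fo(A_J)\times Y$, where $Y$ is central. In this section, ideals and
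isomorphisms are meant in the purely algebraic sense.
\begin{numba}
Let $\ff\sub\cB$ be the linear span of the operators $e_a\wedge e_b$. It is an
ascending union of the Lie algebras ${\mathfrak{so}}(d)$, $d\geq5$, and hence
simple. Let $\ff_n$ be the copy of $\ff$ in the $n$-th component of $\fo(A_J)$,
and let $\fm_n$ be the ideal of $\fg_J$ generated by~$\ff_n$. The elements of
$\fm_n$ are supported in the $n$-th component.
\end{numba}
\begin{la}\label{minimal}
The minimal elements among the non-central ideals of $\fg_J$ are exactly the
ideals $\fm_n$, $n\in\N$.
\end{la}
\begin{proof}
A non-central ideal $\fa$ contains an element $(x,y)$ with $x_n\neq0$ for
some~$n$. Since $x_n$ is skew, there are indices $a\neq c$ with
$\langle x_ne_a,e_c\rangle\neq0$. Choose $b,d$ such that $a,b,c,d$ are
distinct, and put $R=e_c\wedge e_d$. For skew $z$, we have
$[z,v\wedge w]=zv\wedge w+v\wedge zw$. Hence
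\[
[R,[x_n,e_a\wedge e_b]]=Rx_ne_a\wedge e_b+e_a\wedge Rx_ne_b.
\]
The range of $R$ is spanned by $e_c$ and $e_d$, and $Rx_ne_a\neq0$. So this is
a non-zero element of~$\ff$. Thus $\fa\cap\ff_n\neq0$, and the simplicity of
$\ff$ gives $\fm_n\sub\fa$. The ideals $\fm_n$ are non-central, and distinct
ones have zero intersection. The assertion follows.
\end{proof}
\begin{numba}\label{speeds}
For $X=(x,y)\in\fg_J$, let $\mu_n(X)$ be the supremum of all $\mu\geq0$ such
that $-\mu^2$ is an eigenvalue of $(\ad X)^2$ on $\fm_n$, with
$\sup\emptyset=0$. Taking operator norms in the eigenvalue equation shows that
\[
\mu_n(X)\leq2\|x_n\|.
\]
Next, let $c_n\geq0$ and $x_n=c_n\,e_1\wedge e_2$. Since $e_1,e_2\in\cH_0$, we
have $|x_n|_k=c_n$ for all~$k$. Therefore $x\in\fo(A_J)$ if and only if
$\log^+c_n=o(\beta^J_n)$. In this case $\mu_n(x,0)\geq c_n$, because
$(\ad x_n)^2(e_1\wedge e_3)=-c_n^2\,e_1\wedge e_3$.
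\end{numba}
\begin{prop}\label{distinct}
If $\fg_J\cong\fg_{J'}$, then $J$ and $J'$ differ by a finite set.
\end{prop}
\begin{proof}
Let $\Lambda\colon\fg_J\to\fg_{J'}$ be an isomorphism, and write
$\beta=\beta^J$, $\beta'=\beta^{J'}$. By Lemma~\ref{minimal}, there is a
permutation $\pi$ of $\N$ with $\Lambda(\fm_n)=\fm_{\pi(n)}$. Consequently
$\mu_{\pi(n)}(\Lambda X)=\mu_n(X)$ for all $X$ and~$n$.

Suppose that $\beta_n/\beta'_{\pi(n)}\to\infty$ along an infinite set
$M\sub\N$. Put $c_n=\exp(\beta'_{\pi(n)})$ for $n\in M$, and $c_n=0$ otherwise.
By {\bf\ref{speeds}}, the sequence $x=(c_n\,e_1\wedge e_2)_n$ lies in
$\fo(A_J)$. Its image $(x',y')=\Lambda(x,0)$ satisfies
\[
2\|x'_{\pi(n)}\|\geq\exp(\beta'_{\pi(n)})\qquad\mbox{for all $n\in M$.}
\]
This contradicts $\|x'\|^{J'}_{0,1/2}<\infty$. Hence $\beta_n/\beta'_{\pi(n)}$
is bounded. The same argument for $\Lambda^{-1}$ shows that its reciprocal is
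bounded.

Write $\beta_n=a!$ and $\beta'_{\pi(n)}=b!$, where $a\in\{2n,2n+1\}$ and
$b\in\{2\pi(n),2\pi(n)+1\}$. If $a\neq b$, then one of the ratios $a!/b!$ and
$b!/a!$ is at least $2n$. So $a=b$ for all large~$n$. For these $n$, we have
$\pi(n)=n$, and $n\in J$ if and only if $n\in J'$.
\end{proof}

\section{Regular Lie group structures need not be unique}\label{secB}
\begin{thm}\label{mainB}
Let $Y$ be as in Lemma~{\rm\ref{common}}. The Polish group
$G=O(A_\emptyset)\times Y$ has compatible regular Lie group structures $G_J$,
$J\sub\N$, with the following properties.
\begin{itemize}
\item[\rm (a)]
Each $G_J$ is diffeomorphic to the Fr\'echet space $Y$, which has a weakly
dominating norm. In particular, $G$ is contractible.
\item[\rm (b)]
The identity map $G_J\to G_{J'}$ is smooth if and only if $J'\setminus J$ is
finite.
\item[\rm (c)]
$L(G_J)$ and $L(G_{J'})$ are isomorphic as abstract Lie algebras if and only if
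$J$ and $J'$ differ by a finite set.
\end{itemize}
Hence $G$ carries $2^{\aleph_0}$ pairwise non-isomorphic regular
Fr\'echet--Lie group structures.
\end{thm}
\begin{proof}
The group $O(A_\emptyset)$ is closed in the separable Fr\'echet space
$A_\emptyset^+$, so $G$ is Polish. Fix $J$. By Lemma~\ref{same},
$G=O(A_J)\times Y$ as a topological group. By Lemma~\ref{common},
$Y\cong c_0(V(A_J))\times Z$ for a Fr\'echet space~$Z$. The algebra $A_J$ is
admissible by Lemmas~\ref{lemE} and~\ref{lemC}. Proposition~\ref{factor} now
provides a regular Lie group structure $G_J$ which satisfies (a) and has Lie
algebra~$\fg_J$. A map into $G_J$ is smooth exactly when it is smooth into
$A_J^+\times Y$.

If $J'\setminus J$ is finite, then $\beta^J_n\leq\beta^{J'}_n$ for all
large~$n$. Thus $A_J\sub A_{J'}$ continuously, and the identity
$G_J\to G_{J'}$ is smooth. If $J'\setminus J$ is infinite, put $c_n=e^{(2n)!}$
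for $n\in J'\setminus J$, and $c_n=0$ otherwise. By {\bf\ref{speeds}}, the
sequence $x=(c_n\,e_1\wedge e_2)_n$ lies in $A_J$ but not in $A_{J'}$. The path
$t\mapsto((e^{tx_n})_n,0)$ is smooth in $G_J$ by Lemma~\ref{lemE}. It is not
smooth in $G_{J'}$, since its derivative at $0$ could only be $(x,0)$. This
proves (b).

If $J$ and $J'$ differ by a finite set, then $G_J=G_{J'}$ by (b). The other
implication in (c) is Proposition~\ref{distinct}. Finally, the subsets of $\N$
fall into $2^{\aleph_0}$ classes modulo finite sets.
\end{proof}
\begin{cor}
There is a smooth homomorphism between regular Fr\'echet--Lie groups which is a
homeomorphism, but whose differential is not surjective. Its inverse is a
continuous isomorphism which is not smooth.
\end{cor}
\begin{proof}
Take the identity $G_\N\to G_\emptyset$. Its differential at $1$ is the proper
inclusion $\fg_\N\to\fg_\emptyset$.
\end{proof}

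\appendix
\section{Short paths in tame Lie groups}
The following fact was used in Lemma~\ref{stay}. It is a direct application of
the Nash--Moser theorem, and we claim no novelty for it. We use that theorem in
the form \cite[Part~III, Thm.\,1.1.1]{Ham}: a smooth tame map $P$ between open
subsets of tame spaces is locally invertible, with smooth tame local inverses,
if every $dP(\zeta,\cdot)$ is bijective and the inverses form a smooth tame map
in both variables.
\begin{la}\label{tame}
Let $G$ be a tame Lie group and $U$ an identity neighbourhood. There is a
$0$-neighbourhood in $C([0,1],L(G))$ each of whose elements equals $\delta g$
for some $C^1$-path $g$ in $U$ with $g(0)=1$.
\end{la}
\begin{proof}
By means of a tame chart, identify an open identity neighbourhood inside $U$
with an open $0$-neighbourhood $W\sub E=L(G)$. For $x\in W$ and $v\in E$,
consider the left and right translates $\omega(x,v)=x^{-1}v$ and
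$\kappa(x,v)=vx$, and the vector $\Ad(x)v$. These maps are smooth tame, being
partial derivatives of compositions of the group operations.

Grade $F=C([0,1],E)$ by the supremum seminorms. If $E$ is a tame direct summand
of $\Sigma(B)$, then $F$ is a tame direct summand of $C([0,1],\Sigma(B))$. The
latter space is tamely isomorphic to $\Sigma(C([0,1],B))$, so $F$ is tame.
Pointwise composition with a smooth tame map is smooth by {\bf\ref{superpos}}.
It is tame together with all its derivatives, because the image of a path is
covered by finitely many neighbourhoods on which tame estimates hold. The
operator $I\colon F\to F$, $I\zeta(t)=\int_0^t\zeta(s)\,ds$, is tame as well.

On the open set of all $\zeta\in F$ for which $g=I\zeta$ is a path in $W$,
define the smooth tame map
\[
P(\zeta)=\omega(g,\zeta)=\delta g.
\]
Given $\zeta_1\in F$, write $I\zeta_1=\kappa(g,\eta)$. Then $\eta$ is a
$C^1$-path with $\eta(0)=0$. The usual formula for the variation of a
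logarithmic derivative reads $dP(\zeta,\zeta_1)=\Ad(g)^{-1}\eta'$. Hence, for
$\xi\in F$, the equation $dP(\zeta,\zeta_1)=\xi$ has the unique solution
\[
\zeta_1=\frac d{dt}\,\kappa\big(g,I(\Ad(g)\xi)\big)
=d\kappa\Big(\big(g,I(\Ad(g)\xi)\big),\big(\zeta,\Ad(g)\xi\big)\Big).
\]
This is a smooth tame function of $(\zeta,\xi)$. By the Nash--Moser theorem,
the image of $P$ is a neighbourhood of $P(0)=0$.
\end{proof}

\end{document}
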